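\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\la}{\lambda}
\newcommand{\w}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\cc}{\mathsf c}
\newcommand{\ee}{\mathbf e}
\newcommand{\B}{\mathcal B}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}

\title[Fluctuations of monochromatic random waves]{Optimal Variance Bounds and
Central Limit Theorems for Zeros and Critical Points of Monochromatic Random Waves}
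\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the nodal volume and the number of critical points of a monochromatic
random wave of frequency $\la$ on a closed $n$-manifold. Under the hypotheses of
Canzani and Hanin we lower their bound $O(\la^{-(n-1)/2})$ for the normalized
variances to $o(\la^{-(n-1)})$, show that no better rate is possible, and prove a
central limit theorem. For spectral windows of sufficiently large width $\eta$ the
central limit theorem holds on every manifold. So do the Euclidean variance
asymptotics, with their exact constants, when $\la^{1/3}\ll\eta\ll\la$. The
exponent $1/3$ is sharp.
\end{abstract}
\maketitle

\section{Introduction}

This article determines how large the fluctuations of the zeros and critical points
of a monochromatic random wave can be, and shows that they are Gaussian. Let $(M,g)$
be a closed, connected, smooth Riemannian manifold of dimension $n\ge2$. Fix a real
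orthonormal eigenbasis of the nonnegative Laplacian, $\Delta\varphi_j=\la_j^2\varphi_j$,
and independent standard Gaussians $a_j$. For a width $\eta=\eta(\la)$ with
$1\le\eta=o(\la)$, put
\begin{equation}\label{E:wave}
\phi_\la=N^{-1/2}\sum_j w_j^{1/2}a_j\varphi_j,\qquad
w_j=\one_{[\la,\la+\eta]}(\la_j),\qquad N=\frac{1}{\vol(M)}\sum_jw_j .
\end{equation}
Given a bounded measurable $\psi:M\to\R$, we let $X_\la(\psi)$ stand for either of
\[
\la^{-1}\int_{\phi_\la^{-1}(0)}\psi\,d\mathcal H^{n-1}
\qquad\text{and}\qquad
\la^{-n}\sum_{d\phi_\la(x)=0}\psi(x).
\]
Every statement about $X_\la$ applies to both statistics.

For $\eta=1$, Canzani and Hanin \cite[Thm.~1]{CH} proved that
$\Var X_\la(\psi)=O(\la^{-(n-1)/2})$. They assume isotropic scaling (IS) and
short-range correlations (SR), which we recall in Section \ref{S:IS}. For random
waves on Euclidean space the variance has the much smaller order
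\[
v_\la:=\la^{-n}\quad(n\ge3),\qquad\qquad v_\la:=\la^{-2}\log(\la/\eta)\quad(n=2).
\]
We say that \emph{Berry's law} holds if
\begin{equation}\label{E:Berry}
\Var X_\la(\psi)=\Big(\beta_n\int_M\psi^2\,dv_g+o(1)\Big)v_\la ,
\end{equation}
where $\beta_n>0$ is the Euclidean constant defined in Section \ref{S:constants}.
For $n=2$ it is $1/(256\pi)$ for zeros and $1/(216\pi^3)$ for critical points. We say
that \emph{the CLT holds} if $(X_\la(\psi)-\E X_\la(\psi))/\sqrt{\Var X_\la(\psi)}$
converges in law to a standard Gaussian.

\begin{theorem}\label{T:main}
Let $\eta=1$, assume {\rm(IS)}, and let $\psi$ be bounded and measurable.
\begin{enumerate}
\item[(i)] As $\la\to\infty$,
\begin{equation}\label{E:main}
\Var X_\la(\psi)=o(\la^{1-n}).
\end{equation}
If $(M,g)$ has no conjugate points and $\psi$ is Lipschitz, then
\begin{equation}\label{E:log}
\Var X_\la(\psi)=O\big(\la^{1-n}(\log\la)^{-2}\big).
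\end{equation}
\item[(ii)] Let $\|\psi\|_2\ne0$. If $n\ge3$ assume {\rm(SR)}, and if $n=2$ assume
$\psi\ge0$. Then $\Var X_\la(\psi)\ge c\,v_\la$ for large $\la$, and the CLT holds.
\item[(iii)] The bound \eqref{E:main} is optimal. For every positive function
$\delta(\la)\to0$ there is a smooth metric on $S^1\times S^{n-1}$, satisfying
{\rm(IS)} and {\rm(SR)}, for which
\[
\limsup_{\la\to\infty}\frac{\Var X_\la(1)}{\delta(\la)\la^{1-n}}=\infty .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
The metrics in (iii) satisfy the geodesic condition \eqref{E:nonfocal} of \cite{CH}.
Thus Berry's law is false in the generality of \cite[Thm.~1]{CH}, by almost a full
power of $\la$. Theorems \ref{T:wide} and \ref{T:smooth} show that it becomes true on
every manifold once the window is widened enough or its edges are smoothed.
\end{remark}

\subsection{Prior results}\label{S:prior}
The closest work is that of Stecconi and Todino \cite{ST2}. For the total nodal volume
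on manifolds without conjugate points, with $\eta=1$, they prove the bound
$O(\la^{1-n}/\log\la)$, which \eqref{E:log} improves by a logarithm. They also give
upper bounds for growing windows, and the exact order for windows of length comparable
to $\la$. They leave the order in the monochromatic regime open and ask for a central
limit theorem. Their earlier paper \cite{ST1} shows that the second Wiener chaos of the
nodal volume is controlled by the deviation of the field from isotropy. Proposition
\ref{P:second} rests on the same principle. For critical points on general manifolds
we know of no improvement on \cite{CH}.

The cancellation behind \eqref{E:Berry} was discovered by Berry \cite{Be}. On $\R^2$,
the variance asymptotics and CLT for nodal length are due to Nourdin, Peccati and Rossi
\cite{NPR}. Gass \cite{Ga} treats zeros and critical points on $\R^n$. On $S^2$ the
variances were found by Wigman \cite{Wi} and by Cammarota and Wigman \cite{CW}, and the
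nodal CLT by Marinucci, Rossi and Wigman \cite{MRW}. The spherical constants $1/32$ and
$1/(27\pi^2)$ equal $2\vol(S^2)\beta_2$, the factor $2$ reflecting antipodal symmetry.
On surfaces without conjugate points, Dierickx, Nourdin, Peccati and Rossi \cite{DNPR}
prove a CLT for the nodal length in shrinking balls.

\subsection{Isotropic scaling and short-range correlations}\label{S:IS}
Write $h=1/\la$ and $d=d_g(x,y)$, and let $\Pi(x,y)=\E[\phi_\la(x)\phi_\la(y)]$. With
$d\w$ the uniform probability measure on $S^{n-1}$, put
$\B(|u|)=\int e^{i\ip u\w}d\w$. This is the covariance of the frequency $1$ random
wave $\phi_\infty$ on $\R^n$.

\begin{definition}
Condition (IS) holds if $N\ge c\,\eta\la^{n-1}$ and, uniformly in $x\in M$,
\[
\Pi(\exp_xhu,\exp_xhu')\longrightarrow\B(|u-u'|)\quad\text{in }C^\infty_{\rm loc}.
\]
Condition (SR) holds if, for $k,l\le2$,
\[
\lim_{R\to\infty}\ \limsup_{\la\to\infty}\ \sup_{d\ge Rh}
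|(h\nabla_x)^k(h\nabla_y)^l\Pi|=0 .
\]
\end{definition}

Up to normalization, (IS) is \cite[Def.~1]{CH} restricted to bounded balls, together
with the lower bound on $N$ used in the proof there. The two hypotheses of \cite{CH}
together imply (SR). Let $\mathcal L_{x,y}\subset S_xM$ be the set of directions of
geodesics that reach $y$ at a positive time. By \cite[\S1.5]{CH}, both hypotheses hold
for $\eta=1$ when
\begin{equation}\label{E:nonfocal}
|\mathcal L_{x,y}|=0\qquad\text{for all }x,y\in M .
\end{equation}

\subsection{Wider windows on arbitrary manifolds}
Once the width exceeds a constant, no geometric assumption is needed.

\begin{theorem}\label{T:wide}
For every $(M,g)$ there is $\eta_0$ such that {\rm(i)} and {\rm(ii)} hold whenever
$\eta_0\le\eta=o(\la)$.
\begin{enumerate}
\item[(i)] If $\psi$ is bounded and $\|\psi\|_2\ne0$, then
$c\,v_\la\le\Var X_\la(\psi)\le C\eta^{-1}\la^{1-n}$ for large $\la$, and the CLT holds.
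\item[(ii)] If $\psi$ is Lipschitz, then
\begin{equation}\label{E:wide}
\Var X_\la(\psi)\le C\big(v_\la+\eta^{-3}\la^{1-n}\big).
\end{equation}
If also $\eta^{-3}\la^{1-n}=o(v_\la)$, for instance if $\eta/\la^{1/3}\to\infty$, then
Berry's law holds.
\item[(iii)] The second term in \eqref{E:wide} is optimal. There are a metric on
$S^1\times S^{n-1}$ and $c,\eta_1>0$ with the following property. For all large
$\la_*$ and all $\eta\in(\frac12+\mathbb Z)\cap[\eta_1,\la_*^{1/2}]$, some
$\la\in[\la_*,\la_*+2]$ satisfies $\Var X_\la(1)\ge c\,\eta^{-3}\la^{1-n}$.
\end{enumerate}
\end{theorem}

\subsection{Smooth windows and the second chaos}
Fix $\iota>0$, at most half the injectivity radius. Let $\mathcal S_T$ be the space of
real Schwartz functions on $\R$ whose Fourier transform is supported in $[-T,T]$. For a
function $m$ on $\R$ put
\[
m_\la(s)=m\Big(\frac{s-\la}\eta\Big)+m\Big(\frac{-s-\la}\eta\Big),\qquad
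\bar m=\int m .
\]
The \emph{sharp window} \eqref{E:wave} has $w_j=\chi_\la(\la_j)$ with
$\chi=\one_{[0,1]}$. A \emph{smooth window} is given by the same formula with
$0\le\chi\in\mathcal S_\iota$ and $\bar\chi=1$. We write $X[q]$ for the projection of
$X$ onto the $q$-th Wiener chaos.

\begin{theorem}\label{T:smooth}
Let $1\le\eta=o(\la)$, and let $\psi$ be bounded with $\|\psi\|_2\ne0$. Assume one of
the following:
\begin{enumerate}
\item[(a)] the window is smooth;
\item[(b)] $\eta\to\infty$;
\item[(c)] $(M,g)$ has no conjugate points;
\item[(d)] $n\ge4$, and {\rm(IS)} and {\rm(SR)} hold.
\end{enumerate}
Then the CLT holds, and
\begin{equation}\label{E:rest}
\Var\big(X_\la(\psi)-X_\la(\psi)[2]\big)=\Big(\beta_n\int_M\psi^2\,dv_g+o(1)\Big)v_\la .
\end{equation}
In case {\rm(a)}, Berry's law holds for every Lipschitz $\psi$.
\end{theorem}

\begin{remark}
We do not decide whether Berry's law holds for the sharp unit window in negative
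curvature. By \eqref{E:rest} and Proposition \ref{P:second}, it would follow from a
relative remainder $o(\la^{-1/2})$ in the local Weyl law for that window, with
derivatives. The remainder available from \cite{Ke} is $O(1/\log\la)$.
\end{remark}

\subsection{Novel aspects of the paper}
Like \cite{KL,NPR,Ga,ST2}, we use the Wiener chaos expansion. Three further ingredients
let us do without any rate of decay for $\Pi$. First, the variance of a fixed chaos is
monotone in the weights $w_j$, so a sharp window can be compared with windows that only
see short geodesics. Second, Sogge's $L^6$ estimate implies that a wavelength ball is
strongly correlated with only boundedly many others. Third, polynomial approximation
bounds all local moments under a one-point non-degeneracy condition. The lower bounds in
Theorems \ref{T:main}(iii) and \ref{T:wide}(iii) come from the jump of the second chaos
as an edge of the window crosses an anisotropic cluster of eigenvalues.

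\subsection{Outline}
Section \ref{S:Euclid} contains the Euclidean computations, and Section \ref{S:local}
the kernel and moment estimates. Section \ref{S:global} proves the variance estimates
and central limit theorems. Section \ref{S:optimal} constructs the examples. Estimates
are for large $\la$. Unless stated otherwise, constants may depend on $(M,g)$, $\chi$
and $\psi$, but not on $\la$ or $\eta$.

%==========================================================
\section{Analysis of Frequency $1$ Random Waves on $\R^n$}\label{S:Euclid}

\subsection{Kac-Rice densities}
Let $Jf=(f,\nabla f)$ in the case of zeros and $Jf=(\nabla f,\nabla^2f)$ in the case of
critical points. These jets lie in a Euclidean space $E$ on which $O(n)$ acts, and we
write its elements as $z=(z',z'')$. Let $\ee(\w)$ be the jet at $0$ of $e^{i\ip u\w}$, so
that $\ee(-\w)=\bar\ee(\w)$, and put $S_\w=\re(\ee(\w)\otimes\bar\ee(\w))$. The
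covariance of $J\phi_\infty$ is
\[
K_\infty(u)=\int e^{i\ip u\w}\,\ee(\w)\otimes\bar\ee(\w)\,d\w,\qquad
\Sigma_\infty:=K_\infty(0)=\int S_\w\,d\w .
\]
The components of $\ee$ are linearly independent on the sphere, so $\Sigma_\infty>0$.

For $\Sigma>0$ let $p_\Sigma$ be the centered Gaussian density on $E$ with covariance
$\Sigma$. Put $\mathsf w(z'')=|z''|$ for zeros and $\mathsf w(z'')=|\det z''|$ for
critical points. Define symmetric tensors $\cc_q(\Sigma)$ by
\[
\Psi(\Sigma,b):=\int\mathsf w(z'')\,p_\Sigma\big((0,z'')-b\big)\,dz''
=\sum_{q\ge0}\ip{\cc_q(\Sigma)}{b^{\otimes q}} .
\]
They are smooth in $\Sigma$ and vanish for odd $q$. For complex $b$ we have
$|\Psi(\Sigma,b)|\le Ce^{C|b|^2}$. Cauchy's estimates on polydiscs of radius $\sqrt q$
therefore give, uniformly on compact sets of positive matrices,
\begin{equation}\label{E:cq}
q!\,|\cc_q(\Sigma)|^2\le C_0^q\qquad(q\ge1).
\end{equation}

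Abbreviate $\cc_q=\cc_q(\Sigma_\infty)$. These tensors are $O(n)$-invariant. For any
invariant symmetric tensor $\cc$ of even order $q$, the number
\[
\hat\cc=\ip{\cc}{\ee(\w)^{\otimes q/2}\otimes\bar\ee(\w)^{\otimes q/2}}
\]
is real and independent of $\w$. We have $\Psi(t\Sigma,0)=\Psi(\Sigma,0)$ for $t>0$, and
the heat equation $\partial_\Sigma\Psi[S]=\frac12\ip S{\partial_b^2\Psi}$. Hence
\begin{equation}\label{E:heat}
\hat\cc_2=\ip{\cc_2}{\Sigma_\infty}=0,\qquad
\ip{d\cc_2(\Sigma_\infty)S}{S'}=6\ip{\cc_4}{S\otimes S'} .
\end{equation}
The numbers $\hat\cc_q$ are encoded by the entire function
\begin{equation}\label{E:D}
D(t)=\frac1{2\pi}\int_0^{2\pi}\Psi\big(\Sigma_\infty,t\re(e^{i\vartheta}\ee(\w))\big)\,d\vartheta
=\sum_{q\text{ even}}2^{-q}\binom q{q/2}\hat\cc_q\,t^q .
\end{equation}

\subsection{The fourth coefficient}
The fourth chaos of Euclidean random waves is studied in \cite{NPR,Ga}. We need the
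following explicit non-vanishing statement.

\begin{proposition}\label{P:c4}
We have $\hat\cc_4<0$, and $\hat\cc_q\ne0$ for infinitely many $q$. If $n=2$, then
$\hat\cc_4=-1/(96\sqrt2)$ for zeros and $\hat\cc_4=-1/(72\sqrt3\,\pi)$ for critical
points.
\end{proposition}

\begin{proof}
For real $t$ we have $|D(t)|\le C(1+|t|)$, since in the case of critical points the
Hessian is perturbed by a matrix of rank one. If $\hat\cc_4\ne0$, then $D$ is therefore
not a polynomial. So it suffices to compute $\hat\cc_4$.

\emph{Zeros.} The integrand in \eqref{E:D} is
$\cc_0e^{-t^2\cos^2\vartheta/2}\Phi(t\sin\vartheta)$, where
\[
\Phi(t)=\frac{\E|\nabla\phi_\infty(0)+t\w|}{\E|\nabla\phi_\infty(0)|}
={}_1F_1\Big(-\frac12;\frac n2;-\frac{nt^2}2\Big)
=1+\frac{t^2}2-\frac{nt^4}{8(n+2)}+\cdots .
\]
This gives $\hat\cc_4=-\frac{n-1}{12(n+2)}\cc_0$. For $n=2$ we have $\cc_0=1/(2\sqrt2)$.

\emph{Critical points.} The Hessian $H=\nabla^2\phi_\infty(0)$ is independent of the
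gradient. Its density is proportional to $e^{-\mathcal Q(H)/2}$, where
$\mathcal Q(H)=\frac n2\big((n+2)\tr H^2-(\tr H)^2\big)$. The integrand in \eqref{E:D} is
now $\cc_0e^{-nt^2\sin^2\vartheta/2}\Phi(t\cos\vartheta)$, with
\[
\Phi(t)=\E|\det(H+te_1e_1^T)|\big/\E|\det H| .
\]
From $\hat\cc_2=0$ we get $\Phi''(0)=n$, and then
$24\hat\cc_4=\cc_0(n^2+\Phi^{(4)}(0))$.

Let $H'$ be $H$ without its first row and column. Then
$\partial_{H_{11}}^2|\det H|=2(\det H')^2\delta(\det H)$. Putting the other two
derivatives on the Gaussian density, we find
\[
\Phi^{(4)}(0)=n\Big(\langle L^2\rangle-\frac{n(n+1)}2\Big),\qquad
L=\frac n2\big((n+2)H_{11}-\tr H\big),
\]
where $\langle\cdot\rangle$ is the average for the measure
$(\det H')^2\delta(\det H)e^{-\mathcal Q/2}dH$. Let $\zeta$ be a unit vector in
$\ker H$ and let $\tilde H=H|_{\zeta^\perp}$, so that $\det H'=\zeta_1^2\det\tilde H$. By
Weyl's integration formula the measure is proportional to
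\[
\zeta_1^4\,(\det\tilde H)^2e^{-\mathcal Q(\tilde H)/2}\,d\zeta\,d\tilde H .
\]
Homogeneity gives $\langle\mathcal Q\rangle=(n-1)(n+4)/2$. The squared first components
of the eigenvectors are independent of the eigenvalues and have the Dirichlet law with
parameters $(\frac52,\frac12,\dots,\frac12)$. Thus
\[
\langle H_{11}\tr H\rangle=\frac{\langle(\tr H)^2\rangle}{n+4},\qquad
\langle H_{11}^2\rangle=\frac{\langle(\tr H)^2+2\tr H^2\rangle}{(n+4)(n+6)} .
\]
Substituting, we obtain
\begin{equation}\label{E:c4crit}
\frac{24\hat\cc_4}{\cc_0}=\frac{2n^2}{(n+4)(n+6)}
\Big(n\langle(\tr H)^2\rangle-(n-1)(n+4)\Big).
\end{equation}

Let $G_k$ be a $k\times k$ GOE matrix with off-diagonal variance $1$. K\"osters \cite{Ko}
proved
\[
\sum_{k\ge0}\E\det(G_k+\xi I)^2\,\frac{z^k}{k!}
=\frac{e^{\xi^2z/(1+z)}}{(1-z)^{5/2}(1+z)^{1/2}} .
\]
Let $\mathcal D_k(s)$ be the average of $\E\det(G_k+\xi I)^2$ over a centered Gaussian
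$\xi$ of variance $s$. Its exponential generating function is
$\mathcal G=(1-z)^{-5/2}(1-(2s-1)z)^{-1/2}$. At $s=2/3$ the Taylor coefficients of
$\mathcal G$ are increasing, and $\partial_s\mathcal G=z(1-z/3)^{-1}\mathcal G$. Hence
$\mathcal D_k'/\mathcal D_k\le3/2$ there.

Take $k=n-1$. The matrix $Y=G_k+\xi I$ has density proportional to
$\exp(-\frac14(\tr Y^2-\tau(\tr Y)^2))$, where $s=2\tau/(1-k\tau)$. The integral of
$(\det Y)^2$ against this exponential is a constant times
$(1-k\tau)^{-1/2}\mathcal D_k(s)$. Our measure corresponds to $Y=\sqrt{n(n+2)}\,\tilde H$,
$\tau=1/(n+2)$ and $s=2/3$. Logarithmic differentiation in $\tau$ yields
\[
n\langle(\tr H)^2\rangle=\frac{2(n-1)}3+\frac{8(n+2)}9\,
\frac{\mathcal D_k'(2/3)}{\mathcal D_k(2/3)}\le2n+2 .
\]
So \eqref{E:c4crit} is negative for $n\ge3$. For $n=2$ we have $\mathcal D_1=2+s$, which
gives $\hat\cc_4=-\cc_0/36$. In that case
$\cc_0=\frac1{8\pi}\E|2a_1^2-a_2^2-a_3^2|=1/(2\sqrt3\,\pi)$.
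\end{proof}

\subsection{The limiting constants}\label{S:constants}
For an invariant symmetric tensor $\cc$ of even order $q\ge4$, put
\[
\gamma(\cc)=\int_{\R^n}\ip{\cc}{K_\infty(u)^{\otimes q}\cc}\,du\quad(n\ge3),\qquad
\gamma(\cc)=\frac3\pi\,\hat\cc^2\quad(n=2,\ q=4).
\]
The integral converges because $|K_\infty(u)|\le C(1+|u|)^{-(n-1)/2}$. We define
\[
\beta_2=24\,\gamma(\cc_4),\qquad
\beta_n=\sum_{q\ge4\text{ even}}q!\,\gamma(\cc_q)\quad(n\ge3).
\]
Convergence of the series is shown in Section \ref{S:end}. The next lemma is a case of
the spectral criterion of \cite{Ga}.

\begin{lemma}\label{L:pos}
We have $\gamma(\cc)\ge0$, and $\gamma(\cc)>0$ if $\hat\cc\ne0$.
\end{lemma}

\begin{proof}
Let $n\ge3$. Push the measure
$|\ip\cc{\ee(\w_1)\otimes\dots\otimes\ee(\w_q)}|^2d\w_1\cdots d\w_q$ forward by the map
$\sum\w_i$. The Fourier transform of the image is the integrand of $\gamma(\cc)$. So the
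image has a continuous density, whose value at $0$ is $(2\pi)^{-n}\gamma(\cc)$.

If $\hat\cc\ne0$, the weight is positive at $(\w,-\w,\dots,\w,-\w)$. Rotate one antipodal
pair slightly. The weight stays positive and the sum stays zero, and the map is now a
submersion. Hence the density at $0$ is positive.
\end{proof}

%==========================================================
\section{Local Results: Kernels and Moments}\label{S:local}

On $M$ we use the rescaled jets $Jf=(f,h\nabla f)$ and $Jf=(h\nabla f,h^2\nabla^2f)$, read
in orthonormal frames. Put $N_0=(2\pi)^{-n}|S^{n-1}|\,\eta\la^{n-1}$. For a bounded,
rapidly decreasing function $m$, let
\[
\Pi_m(x,y)=N_0^{-1}\sum_jm_\la(\la_j)\varphi_j(x)\varphi_j(y),\qquad K_m=J_xJ_y\Pi_m .
\]
Then $\Pi=(N_0/N)\Pi_\chi$, and $N/N_0$ is the mean of $\Pi_\chi(x,x)$. Set
\[
K=J_xJ_y\Pi,\qquad\Sigma(x)=K(x,x),\qquad\ep_\la=\sup_x|\Sigma(x)-\Sigma_\infty| .
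\]
Most of our estimates need only the following consequence of (IS):
\begin{equation}\tag{ND}
N\ge cN_0\qquad\text{and}\qquad\Sigma(x)\ge c\,\mathrm{Id}\quad\text{for all }x\in M .
\end{equation}

\subsection{Kernel estimates}
Let $p_c=2(n+1)/(n-1)\le6$. Sogge's theorem \cite{So1} states that a function with
frequencies in $[\mu,\mu+1]$ satisfies
$\|f\|_p\le C(1+\mu)^{\frac{n-1}2-\frac np}\|f\|_2$ for $p_c\le p\le\infty$. By elliptic
regularity, each derivative costs a further factor $1+\mu$. Write
$\partial^{k,l}=(h\nabla_x)^k(h\nabla_y)^l$, and split $\Pi_m$ into unit frequency
intervals. Use the case $p=\infty$ in $x$, and orthogonality or Sogge's theorem in $y$.
This gives
\begin{equation}\label{E:Lp}
|\partial^{k,l}\Pi_m|\le C,\qquad
\int_M|\partial^{k,l}\Pi_m|^2dy\le\frac C{N_0},\qquad
\int_M|\partial^{k,l}\Pi_m|^pdy\le Ch^n
\end{equation}
for $p_c\le p<\infty$, uniformly in $x$.

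\begin{lemma}\label{L:param}
Let $m\in\mathcal S_T$, $1\le\eta\le\la$ and $T\le\iota\eta$. Then $\Pi_m=0$ for
$d>T/\eta$. For $d\le\iota$,
\begin{equation}\label{E:param}
\big|\partial^{k,l}\big(\Pi_m-\bar m\,\B(\la d)\big)\big|
\le C\eta(d+h)(1+\la d)^{-\frac{n-1}2}.
\end{equation}
If $T>\iota\eta$ and there are no conjugate points, then \eqref{E:param} holds with an
additional error $O(h^{(n-1)/2})$, and $\partial^{k,l}\Pi_m=O(h^{(n-1)/2})$ for $d>\iota$.
\end{lemma}

\begin{proof}
We have
$m_\la(\sqrt\Delta)=\frac\eta\pi\int\hat m(\eta t)e^{-it\la}\cos(t\sqrt\Delta)\,dt$, so the
first claim is finite propagation speed. Inserting Hadamard's parametrix
\cite[Ch.~2--3]{So2} to a high order $L$ gives
\[
N_0\Pi_m=\frac{|S^{n-1}|}{(2\pi)^n}\sum_{\nu=0}^Lu_\nu(x,y)
\int_0^\infty\B(sd)\,(s^{-1}\partial_s)^\nu m_\la(s)\,s^{n-1}ds+O_{C^{k+l}}(1),
\]
with $u_\nu$ smooth and $u_0(x,x)=1$. The term $\nu=0$ equals
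\[
N_0\,u_0\int_\R m(t)\,\B((\la+\eta t)d)\,|1+\eta ht|^{n-1}dt .
\]
All derivatives of $\B(t)$ are $O((1+|t|)^{-(n-1)/2})$. So this term, divided by $N_0$,
differs from $\bar m\B(\la d)$ by at most the right side of \eqref{E:param}. In the other
terms each factor $s^{-1}\partial_s$ gains $(\eta\la)^{-1}\le h$, as $m_\la$ is even. The
remainder is acceptable because $N_0^{-1}\le C(d+h)(1+\la d)^{-(n-1)/2}$.

Without conjugate points, apply the parametrix on the universal cover and sum over deck
transformations, as in \cite{Ber}. Boundedly many terms occur, and those with distance
at least $\iota$ are $O(h^{(n-1)/2})$.
\end{proof}

Every bounded, rapidly decreasing function has a nonnegative majorant in each
$\mathcal S_T$. Indeed, take a weighted sum of translates of one nonnegative element that
exceeds $1$ on $[0,1]$. Fix such a majorant $\chi^+\in\mathcal S_\iota$ of $\chi$. Fix
also $\rho\in\mathcal S_1$ with $\bar\rho=1$. For a suitable
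$0\le\rho^+\in\mathcal S_1$, all intervals $[a,b]$ and all $T>0$,
\begin{equation}\label{E:edge}
\Big|\one_{[a,b]}(s)-\int_a^bT\rho(T(s-t))\,dt\Big|\le\rho^+(T(s-a))+\rho^+(T(s-b)).
\end{equation}
In particular there are $m_T^\pm\in\mathcal S_T$ with
\begin{equation}\label{E:sandwich}
m_T^-\le\one_{[0,1]}\le m_T^+,\qquad\bar m_T^+-\bar m_T^-\le C/T .
\end{equation}

\begin{lemma}\label{L:Weyl}
For the sharp window and all $k,R$,
\begin{equation}\label{E:Weyl}
\big\|\Pi_\chi(\exp_xhu,\exp_xhu')-\B(|u-u'|)\big\|_{C^k(B_R\times B_R)}
\le C_1\eta^{-1}+C\eta h,
\end{equation}
where $C_1$ depends only on $n,k,\iota$. In cases {\rm(a)--(c)} of Theorem \ref{T:smooth},
we have $N/N_0\to1$, and {\rm(IS)} and {\rm(SR)} hold.
\end{lemma}

\begin{proof}
If $|m_\la|\le m'_\la$, then Cauchy-Schwarz bounds $\partial^{k,l}\Pi_m$ by the diagonal
values of $\partial^{k,k}\Pi_{m'}$ and $\partial^{l,l}\Pi_{m'}$. Apply \eqref{E:edge} to
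$[\la,\la+\eta]$ with $T=\iota$, and use Lemma \ref{L:param} with width $1$ at each
frequency $t\in[\la,\la+\eta]$. The integral contributes $\B+O(\eta h)$. The two edges
contribute at most $C_1/\eta+O(h)$. This proves \eqref{E:Weyl}.

Case (a) is immediate from Lemma \ref{L:param}. In cases (b) and (c) that lemma applies to
$m_T^\pm$ for each fixed $T$, so
$|\partial^{k,l}(\Pi_\chi-\Pi_{m_T^+})|\le C/T+o(1)$ on $M\times M$. Now let $T\to\infty$.
\end{proof}

Thus (ND) holds on every manifold once $\eta$ exceeds a constant. We shall use three
rates:
\begin{equation}\label{E:rates}
\ep_\la\le C
\begin{cases}
\eta^{-1}+\eta h&\text{for a sharp window with $\eta$ large},\\
\eta h&\text{for a smooth window},\\
1/\log\la&\text{for a sharp window, $\eta=1$, no conjugate points}.
\end{cases}
\end{equation}
The last is due to Keeler \cite[Thms.~1 and 3]{Ke}, who proves in that setting that
$\partial^{k,l}(\Pi_\chi-\B(\la d))=O(1/\log\la)$ uniformly for $d\le\iota$.

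\subsection{Finiteness of local moments}
The general moment bounds of \cite{GS,AL} ask for non-degeneracy of high-order jets, which
fails in the monochromatic limit. We use polynomial approximation instead, in the spirit
of Yomdin \cite{Yo}.

\begin{lemma}\label{L:moments}
Let $G:[-2,2]^k\to\R^k$ be a smooth random field. Assume that the densities of $G(u)$ are
uniformly bounded and that $\E\|G\|_{C^L}<\infty$ for all $L$. Then the number
$\mathcal N$ of non-degenerate zeros of $G$ in $[-1,1]^k$ has all moments, with bounds
depending only on these data.
\end{lemma}

\begin{proof}
The number of zeros in $[-1,1]^k$ with $0<|\det DG|<1/s$ is at most
\[
\liminf_{\delta\to0}\frac1{\vol(B_\delta)}\int\one_{\{|G|<\delta\}}\,s^{-1}\,du .
\]
By Fatou's lemma its mean is at most $C/s$. Fix $L\ge3$ and let $s$ be large. Outside an
event of probability $C_L/s$, we therefore have $\|G\|_{C^{L+1}}\le s$, and
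$|\det DG(z)|\ge1/s$ at each zero $z$ counted by $\mathcal N$.

Then $\|DG(z)^{-1}\|\le1/\tau$ with $\tau=cs^{-k}$, and $\|DG-DG(z)\|\le\tau/4$ on
$B(z,\varrho)$ with $\varrho=c\tau/s$. In particular these zeros are $\varrho$-separated.
Cover $[-1,1]^k$ by $O(r^{-k})$ cubes of side $r=c_L\varrho^{2/L}\ge\varrho$. On the
$\varrho$-neighborhood of one cube, the Taylor polynomial $P$ of $G$ of degree $L$
satisfies
\[
\|G-P\|_{C^1}\le C_Lsr^L\le\tau\varrho/8 .
\]
For $z$ in the cube, $u\mapsto u-DG(z)^{-1}P(u)$ is then a $\frac12$-contraction of
$\bar B(z,\varrho/3)$ into itself. So $P$ has a non-degenerate zero in this ball. The
balls are disjoint, and by B\'ezout's theorem there are at most $L^k$ of them. Hence
\[
\mathbb P\big(\mathcal N>C_Ls^{2k(k+1)/L}\big)\le C_L/s .
\]
Since $L$ is arbitrary, the lemma follows.
\end{proof}

Assume (ND), and let $\phi^x(u)=\phi_\la(\exp_xhu)$. By \eqref{E:Lp} and Sobolev's
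inequality, its $C^L$ norms on bounded sets have bounded means. Almost surely $0$ is a
regular value of $\phi_\la$, respectively of $d\phi_\la$ \cite[Props.~6.5, 6.12]{AW}. For
critical points, apply Lemma \ref{L:moments} to $d\phi^x$. For zeros, apply it to the
restrictions of $\phi^x$ to lines parallel to the axes. By the area formula, the integrals
of these zero counts bound the nodal volume. In both cases,
\begin{equation}\label{E:moments}
\E\big[\big(h^{-n}X_\la(\one_{B(x,h)})\big)^p\big]\le C_p
\qquad\text{for all }x\in M,\ 1\le p<\infty .
\end{equation}

%==========================================================
\section{Global Results: Variance Estimates and Central Limit Theorems}\label{S:global}

In this section we assume (ND) and write $X=X_\la(\psi)$. By \eqref{E:moments}, $X$ is a
square-integrable function of $a=(a_j)$, so it has a chaos expansion $\sum_qI_q(f_q)$. For
$b\in\ell^2$ put $Ub=N^{-1/2}\sum_jw_j^{1/2}b_j\varphi_j$. The Cameron-Martin formula and
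the Kac-Rice formula for the mean \cite[Thms.~6.2, 6.8]{AW} give
\[
\sum_q\ip{f_q}{b^{\otimes q}}=\E X(a+b)=\int_M\psi(x)\,\Psi\big(\Sigma(x),JUb(x)\big)\,dx .
\]
Comparing homogeneous parts, and denoting Wick products by colons, we obtain
\begin{align}
X[q]&=\int_M\psi(x)\,\ip{\cc_q(\Sigma(x))}{{:}J\phi_\la(x)^{\otimes q}{:}}\,dx,\label{E:chaos}\\
\Var X[q]&=q!\iint\psi(x)\psi(y)\,
\ip{\cc_q(\Sigma(x))}{K(x,y)^{\otimes q}\cc_q(\Sigma(y))}\,dx\,dy\qquad(q\ge1).\label{E:var}
\end{align}
Only even $q$ contribute. We put $X^{\ge Q}=\sum_{q\ge Q}X[q]$.

\subsection{The second chaos}
Define
\[
\mathrm{osc}(\psi,h)=\inf_{\psi_1\in C^\infty}\big(\|\psi-\psi_1\|_2+h\|\nabla\psi_1\|_2\big).
\]
This tends to $0$ with $h$, and it is $O(h)$ if $\psi$ is Lipschitz.

\begin{proposition}\label{P:second}
$\Var X[2]\le CN_0^{-1}\big(\ep_\la^2+\mathrm{osc}(\psi,h)^2+\eta^2h^2\big)$.
\end{proposition}

\begin{proof}
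Let $L_1,L_2$ be differential operators built from $h\nabla$, and let $A(x)$ be a matrix
field. The quadratic form $\int\ip{AL_1\phi_\la}{L_2\phi_\la}$ in $a$ has matrix
$(L_2U)^*AL_1U$. Since $\|L_1U\|^2_{\ell^2\to L^2}\le C/N_0$,
\begin{equation}\label{E:HS}
\Var\int_M\ip{AL_1\phi_\la}{L_2\phi_\la}\le2\|L_1U\|^2\|A^*L_2U\|_{\rm HS}^2
\le\frac C{N_0}\int_M|A|^2\,\E|L_2\phi_\la|^2 .
\end{equation}
So we may replace $\cc_2(\Sigma(x))$ by $\cc_2$, and $\psi$ by a smooth $\psi_1$, at the
cost of $CN_0^{-1}(\ep_\la^2+\|\psi-\psi_1\|_2^2)$.

By invariance, $\ip{\cc_2}{Jf^{\otimes2}}$ is a linear combination of $f^2$,
$|h\nabla f|^2$, $(h^2\Delta f)^2$ and $|h^2\nabla^2f|^2$. By \eqref{E:heat} the
coefficients sum to zero. With $R=h^2\Delta-1$, the product rule and Bochner's formula give
\begin{align*}
|h\nabla f|^2-f^2&=fRf+h\dv(f\,h\nabla f),\\
(h^2\Delta f)^2-f^2&=(h^2\Delta f+f)Rf,\\
|h^2\nabla^2f|^2-|h\nabla f|^2&=\ip{h\nabla f}{h\nabla Rf}
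-h^2\mathrm{Ric}(h\nabla f,h\nabla f)+h\dv\big(h^2\nabla^2f(h\nabla f)\big).
\end{align*}
Multiply by $\psi_1$, integrate the divergences by parts, and apply \eqref{E:HS}. Each term
either has a coefficient bounded by $C(h|\nabla\psi_1|+h^2|\psi_1|)$, or contains
$R\phi_\la$. For the latter terms, $\E|(h\nabla)^kR\phi_\la|^2\le C\eta^2h^2$ by
\eqref{E:Lp}.
\end{proof}

\subsection{The fourth chaos}
For a bounded field $\cc(x)$ of symmetric $4$-tensors, define
\begin{align}
\Lambda(m_1,\dots,m_4;\cc)
&=\iint\ip{\cc(x)}{(K_{m_1}\otimes\dots\otimes K_{m_4})(x,y)\,\cc(y)}\,dx\,dy\notag\\
&=N_0^{-4}\sum_{j_1,\dots,j_4}\ \prod_{i=1}^4(m_i)_\la(\la_{j_i})
\Big(\int_M\ip\cc{J\varphi_{j_1}\otimes\dots\otimes J\varphi_{j_4}}\Big)^2.\label{E:mono}
\end{align}
Write $\Lambda(m;\cc)$ when all $m_i$ equal $m$. Then
\[
\Var X[4]=24(N_0/N)^4\Lambda(\chi;\psi\,\cc_4(\Sigma)).
\]
By \eqref{E:mono}, $\Lambda$ is increasing in each $m_i$ when all are nonnegative, and
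$\Lambda(\chi;\cdot)^{1/2}$ is a seminorm. Lemma \ref{L:param} gives
$\int|K_{\chi^+}|^4dy\le Cv_\la$. Schur's test then yields
\begin{equation}\label{E:four}
\Lambda(\chi;\cc)\le\Lambda(\chi^+;\cc)\le Cv_\la\|\cc\|_{L^2}^2 .
\end{equation}

\begin{lemma}\label{L:four}
Let $m_1,\dots,m_4\in\mathcal S_T$. Assume that $T\le\iota\eta$ for large $\la$, or that
there are no conjugate points. If $\cc$ is an invariant tensor, then
\[
\Lambda(m_1,\dots,m_4;\psi\cc)=\big(\bar m_1\cdots\bar m_4\,\gamma(\cc)\|\psi\|_2^2+o(1)\big)v_\la .
\]
\end{lemma}

\begin{proof}
Let $K_\B=\one_{\{d\le\iota/\eta\}}J_xJ_y\B(\la d)$. Integrating the bounds of Lemma
\ref{L:param} and using $\eta h\to0$, we get, uniformly in $x$,
\[
\int|K_\B|^4dy\le Cv_\la,\qquad\int|K_{m_i}-\bar m_iK_\B|^4dy=o(v_\la).
\]
By H\"older's inequality we may replace $K_{m_i}$ by $\bar m_iK_\B$. By Schur's test and
density we may take $\psi$ smooth. For $n\ge3$, substitute $y=\exp_xhu$ and use dominated
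convergence.

Let $n=2$. The region $d\le h$ contributes $O(h^2)$. For $h\le d\le\iota/\eta$ put
$r=\la d$. The asymptotics of $\B=J_0$ give
\[
K_\B=\sqrt{\frac2{\pi r}}\,\re\big(e^{i(r-\pi/4)}\,\ee(\nabla_xd)\otimes\bar\ee(-\nabla_yd)\big)
+O(r^{-3/2}).
\]
Consequently, for some constants $\alpha_k$,
\[
\ip\cc{K_\B^{\otimes4}\cc}=\frac4{\pi^2r^2}
\Big(\frac38\,\hat\cc^2+\sum_{k=\pm2,\pm4}\alpha_ke^{ikr}\Big)+O(r^{-3}).
\]
Integrate against $\psi(y)$ in polar coordinates about $x$. The first term gives
$\frac3\pi\hat\cc^2\psi(x)v_\la+O(h^2)$. The others give $O(h^2)$, after an integration by
parts in $r$ for the oscillating ones.
\end{proof}

For the sharp window, \eqref{E:sandwich} and \eqref{E:mono} imply
\[
0\le\Lambda(m_T^+;\psi\cc)-\Lambda(\chi;\psi\cc)
\le4\Lambda(m_T^+-m_T^-,m_T^+,m_T^+,m_T^+;\psi\cc).
\]
Hence, for every $T\ge1$ allowed in Lemma \ref{L:four},
\begin{equation}\label{E:foursharp}
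\limsup_{\la\to\infty}\big|v_\la^{-1}\Lambda(\chi;\psi\cc_4)-\gamma(\cc_4)\|\psi\|_2^2\big|
\le CT^{-1}\|\psi\|_2^2 ,
\end{equation}
with $C$ independent of $T$ and $\psi$.

On surfaces a lower bound holds with no information on long geodesics. The first step
extends a reduction that Marinucci, Rossi and Wigman \cite{MRW} found on the sphere.

\begin{lemma}\label{L:surface}
Let $n=2$ and $\eta=1$, let the window be sharp, and assume {\rm(IS)}. If $\psi\ge0$, then
$\liminf v_\la^{-1}\Var X[4]\ge c\|\psi\|_2^2$.
\end{lemma}

\begin{proof}
Let $\mathsf t(z)=z'$ for zeros and $\mathsf t(z)=-\tr z''$ for critical points, so that
$\mathsf t(\ee(\w))=1$. The tensor $\cc=\cc_4-\hat\cc_4\mathsf t^{\otimes4}$ has
$\hat\cc=0$. By monotonicity and Lemma \ref{L:four},
\[
\Lambda(\chi;\psi\cc)\le\Lambda(\chi^+;\psi\cc)=o(v_\la).
\]
Put $F=\ip{\mathsf t}{K\mathsf t}$. Using also \eqref{E:four} and $\ep_\la\to0$, we get
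\[
\Var X[4]=24\,\hat\cc_4^2\iint\psi(x)\psi(y)F(x,y)^4\,dx\,dy+o(v_\la).
\]

The kernel $F$ is a nonnegative combination of the $\varphi_j(x)\varphi_j(y)$ with
$\la_j\in[\la,\la+1]$, and $F(x,x)\ge c$. For $\iota h\le r\le\iota$, form
$\chi^+_\la(\sqrt\Delta)$ with width $\iota/r$ in place of $\eta$. Its multiplier is at
least $1$ on $[\la,\la+1]$. Apply it to $F(x,\cdot)$ and evaluate at $x$. Lemma
\ref{L:param} and H\"older's inequality give
\[
c\le\frac{C\la}r\int_{d\le r}(\la d)^{-1/2}|F|\,dy
\le C\la^{1/2}\Big(\int_{d\le r}\frac dr\,F^4\,dy\Big)^{1/4}.
\]
Raise this to the fourth power and sum over dyadic $r\in[\iota h,\delta]$. Since
$\sum_{r\ge d}d/r\le2$, we find
\[
\int_{d\le\delta}F^4dy\ge ch^2\big(\log\la-C_\delta\big),
\]
with $c$ independent of $\delta$. Letting $\delta\to0$ proves the lemma for continuous
$\psi\ge0$. The general case follows from \eqref{E:four} by approximation.
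\end{proof}

\subsection{The higher chaoses}

\begin{proposition}\label{P:tail}
If $\|\psi\|_\infty\le1$, then $\Var X^{\ge6}\le Ch^n\|\psi\|_1^{1/2}$ with $C$ independent
of $\psi$. Moreover,
\begin{equation}\label{E:tail}
\lim_{Q\to\infty}\limsup_{\la\to\infty}h^{-n}\Var X^{\ge Q}=0 .
\end{equation}
\end{proposition}

\begin{proof}
Cover $M$ by $O(h^{-n})$ balls $B_\alpha$ of radius $h$ whose doubles have bounded overlap.
Take a subordinate partition of unity $\zeta_\alpha$ with $|\nabla\zeta_\alpha|\le C/h$, and
set
\[
Y_\alpha=h^{-n}X_\la(\zeta_\alpha\psi),\qquad
s_\alpha=h^{-n}\int_{B_\alpha}|\psi|,\qquad
k_{\alpha\alpha'}=\sup_{B_\alpha\times B_{\alpha'}}|K| .
\]
Sobolev's inequality on $2B_\alpha\times2B_{\alpha'}$ and \eqref{E:Lp} with $p=6$ give
\begin{equation}\label{E:rows}
\sup_\alpha\sum_{\alpha'}k_{\alpha\alpha'}^6\le C .
\end{equation}
So for each $\alpha$, only boundedly many $\alpha'$ have $C_0k_{\alpha\alpha'}>1/2$. For
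these pairs we use Cauchy-Schwarz. For the other pairs and $Q\ge6$, the polarized form of
\eqref{E:var} and \eqref{E:cq} give
\[
|\Cov(Y_\alpha^{\ge Q},Y_{\alpha'}^{\ge Q})|
\le s_\alpha s_{\alpha'}\sum_{q\ge Q}(C_0k_{\alpha\alpha'})^q
\le C2^{-Q}s_\alpha s_{\alpha'}k_{\alpha\alpha'}^6 .
\]
By \eqref{E:rows} and Schur's test,
\begin{equation}\label{E:cells}
\Var X^{\ge Q}\le Ch^{2n}\sum_\alpha\big(\Var Y_\alpha^{\ge Q}+2^{-Q}s_\alpha^2\big).
\end{equation}
The Kac-Rice formula and \eqref{E:moments} give
\[
\E Y_\alpha^2\le(\E|Y_\alpha|)^{1/2}(\E|Y_\alpha|^3)^{1/2}\le Cs_\alpha^{1/2}.
\]
Since $h^n\sum s_\alpha^{1/2}\le C\|\psi\|_1^{1/2}$, the first claim follows.

That claim reduces \eqref{E:tail} to continuous $\psi$. By \eqref{E:cells} it suffices to
show that $\Var Y_\alpha^{\ge Q}\to0$ along any sequence of triples $(\la,\alpha,Q)$ with
$\la,Q\to\infty$. Let $t=1-1/Q$, and let $\phi'$ be an independent copy of $\phi_\la$. Let
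$\tilde Y_\alpha$ be the statistic $Y_\alpha$ of the field
$\tilde\phi=t\phi_\la+\sqrt{1-t^2}\,\phi'$. Mehler's formula gives
\[
\E(Y_\alpha-\tilde Y_\alpha)^2=2\sum_{q\ge1}(1-t^q)\Var Y_\alpha[q]\ge\Var Y_\alpha^{\ge Q}.
\]

Rescale about the center of $B_\alpha$ and pass to a subsequence. The metrics converge to
the flat one, and the test functions converge uniformly. By tightness,
$(\phi_\la,\tilde\phi)$ converges in law in $C^2_{\rm loc}$ to a pair $(f,f)$, where $f$ is
a smooth Gaussian field with non-degenerate jet $Jf$. Almost surely $0$ is a regular value
of $f$, respectively of $df$. At such a field the statistic is jointly continuous in the
field, the metric and the test function. Hence $Y_\alpha-\tilde Y_\alpha\to0$ in
probability, and also in $L^2$ by \eqref{E:moments}.
\end{proof}

\begin{lemma}\label{L:fixed}
Let $n\ge3$ and assume {\rm(IS)} and {\rm(SR)}. For every even $q>p_c$,
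\[
\Var X[q]=\big(q!\,\gamma(\cc_q)\|\psi\|_2^2+o(1)\big)h^n .
\]
This covers $q\ge6$, and also $q=4$ when $n\ge4$.
\end{lemma}

\begin{proof}
By \eqref{E:Lp} and Schur's test, $\Var X[q]\le C_qh^n\|\psi\|_2^2$. So we may take $\psi$
continuous. In \eqref{E:var}, the region $d\ge Rh$ contributes at most
$Ch^n\sup_{d\ge Rh}|K|^{q-p_c}$. On the region $d<Rh$ use (IS). Then let $R\to\infty$ and
use (SR).
\end{proof}

\subsection{The central limit theorem}

\begin{proposition}\label{P:CLT}
If $\Var X\ge c\,v_\la$, then the CLT holds.
\end{proposition}

\begin{proof}
For $r\ge1$ define $U_r:(\ell^2)^{\otimes r}\to L^2(M;E^{\otimes r})$ by
\[
U_r(b_1\otimes\dots\otimes b_r)(x)=JUb_1(x)\otimes\dots\otimes JUb_r(x).
\]
The operator $U_rU_r^*$ has kernel $K^{\otimes r}$, and $\|U_r\|^2\le C_r/N_0$. For $r=1$
this bound was used in \eqref{E:HS}. For $r\ge2$ it follows from Schur's test and the first
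two bounds in \eqref{E:Lp}.

Let $1\le r<q$, and regard $f_q$ as an operator from $(\ell^2)^{\otimes r}$ to
$(\ell^2)^{\otimes(q-r)}$. By \eqref{E:chaos} it equals $U_{q-r}^*\,\psi\cc_q(\Sigma)\,U_r$,
so its norm is at most $C_q/N_0$. Therefore its contractions satisfy
\[
\frac{\|f_q\otimes_rf_q\|}{\Var X}\le\frac{C_q\|f_q\|}{N_0\Var X}
\le\frac{C_q}{N_0\sqrt{v_\la}}\longrightarrow0 .
\]
Any sequence $\la\to\infty$ has a subsequence along which each ratio $\Var X[q]/\Var X$
converges. By \eqref{E:tail} the tails are uniformly small and the limits sum to $1$.
Convergent chaos variances, vanishing contractions and uniformly small tails imply
asymptotic normality \cite[Thm.~6.3.1]{NP}.
\end{proof}

\subsection{Proofs of the variance estimates and limit theorems}\label{S:end}
Since $N_0^{-1}\eta^2h^2=o(h^n)$, Propositions \ref{P:second} and \ref{P:tail} and the bound
\eqref{E:four} give
\begin{equation}\label{E:master}
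\Var X[2]\le C\,\frac{\ep_\la^2+\mathrm{osc}(\psi,h)^2}{\eta\la^{n-1}}+o(v_\la),\qquad
\Var(X-X[2])\le Cv_\la .
\end{equation}
By Proposition \ref{P:CLT}, each CLT follows from the corresponding lower bound on the
variance.

\begin{proof}[Proof of Theorem \ref{T:main}(i) and (ii)]
Under (IS) we have $\ep_\la\to0$, so \eqref{E:master} gives \eqref{E:main}. With the last
rate in \eqref{E:rates} it gives \eqref{E:log}. For $n=2$ the lower bound is Lemma
\ref{L:surface}. For $n\ge3$, Proposition \ref{P:c4} provides an even $q\ge6$ with
$\hat\cc_q\ne0$. Lemmas \ref{L:pos} and \ref{L:fixed} then give $\Var X[q]\ge ch^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:smooth}]
By Lemma \ref{L:Weyl}, (IS) and (SR) hold in all four cases. We claim that
\[
\Var X[4]=\big(24\gamma(\cc_4)\|\psi\|_2^2+o(1)\big)v_\la .
\]
In case (d) this is Lemma \ref{L:fixed}. In the other cases $N/N_0\to1$, and \eqref{E:four}
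lets us replace $\cc_4(\Sigma)$ by $\cc_4$. Case (a) is then Lemma \ref{L:four}. In cases
(b) and (c), let $T\to\infty$ in \eqref{E:foursharp}.

For $n=2$ we have $\Var X^{\ge6}=O(h^2)=o(v_\la)$, which proves \eqref{E:rest}. For $n\ge3$,
sum Lemma \ref{L:fixed} over $q\ge6$ by means of Proposition \ref{P:tail}. This also shows
that $\beta_n<\infty$. Proposition \ref{P:c4} and Lemma \ref{L:pos} give $\beta_n>0$.
Finally, in case (a) with $\psi$ Lipschitz, \eqref{E:rates} and \eqref{E:master} give
$\Var X[2]=o(v_\la)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:wide}(i) and (ii)]
For $\eta_0$ large, (ND) holds by \eqref{E:Weyl}. The upper bounds follow from
\eqref{E:rates} and \eqref{E:master}. For the lower bound, take $T=\iota\eta_0$ in
\eqref{E:foursharp}, and use \eqref{E:four} to compare $\cc_4(\Sigma)$ with $\cc_4$. This
gives
\[
\liminf\big(v_\la^{-1}\Lambda(\chi;\psi\cc_4(\Sigma))\big)^{1/2}
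\ge\big((\gamma(\cc_4)-C/\eta_0)^{1/2}-C/\eta_0\big)\|\psi\|_2 ,
\]
with $C$ independent of $\psi$. The right side is positive for $\eta_0$ large.

If $\psi$ is Lipschitz and $\eta^{-3}\la^{1-n}=o(v_\la)$, then $\eta\to\infty$ and
$\Var X[2]=o(v_\la)$. Berry's law then follows from \eqref{E:rest}.
\end{proof}

%==========================================================
\section{Optimality: Proof of Theorems \ref{T:main}(iii) and \ref{T:wide}(iii)}\label{S:optimal}

Open sets of periodic geodesics are a classical source of eigenvalue clusters; see
\cite{DG,SV}. We use a thin spherical belt, whose clusters are strongly anisotropic.

\subsection{A family of metrics}
On $M=(\R/2\pi\mathbb Z)\times S^{n-1}$, with $r\in[-\pi,\pi]$, consider
\[
g_\kappa=A(r)^2dr^2+f(r)^2g_{S^{n-1}},\qquad f=\frac{3+\cos r}4,\qquad
A^2=\frac{\cos^2(r/2)}{2(1+f)}+\kappa(r).
\]
Where $\kappa=0$ we have $A^2dr^2=df^2/(1-f^2)$. So if $\kappa$ vanishes on $[-a,a]$, the
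belt $\{|r|<a\}$ is isometric to a neighborhood of the equator in the unit sphere $S^n$.

We take $\kappa$ in the Fr\'echet space of smooth functions vanishing to infinite order at
$r=0$. Let $\mathcal F$ be a small open neighborhood of $e^{-1/(1-\cos r)}$ in this space,
on which $g_\kappa$ is a metric and one value of $\iota$ can be used. For $a\ge0$ let
$\mathcal F_a\subset\mathcal F$ consist of the functions
\[
\kappa=P(r)\,e^{-1/(\cos a-\cos r)}\,\one_{\{|r|>a\}},\qquad
P\text{ a trigonometric polynomial}.
\]
Functions vanishing near $0$ are dense in $\mathcal F$. Dividing such a function by the
exponential and approximating the quotient, we see that $\mathcal F_0$ is dense. So is
$\bigcup_{0<a<a_0}\mathcal F_a$, for each $a_0>0$.

Split a unit covector as $\w=(\w_r,\w_\theta)$ in an orthonormal frame. The Clairaut
integral $\sigma=f(r)|\w_\theta|$ is constant along geodesics.

\begin{lemma}\label{L:geo}
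Condition \eqref{E:nonfocal} holds on a dense $G_\delta$ subset of $\mathcal F$. For
$\kappa\in\mathcal F_a$, the periodic covectors with $\sigma<f(a)$ have Liouville measure
zero.
\end{lemma}

\begin{proof}
Let $\kappa\in\mathcal F_a$ with $a\ge0$. A geodesic arc from level $r_0$ to level $r_1$
projects to a great circle of $S^{n-1}$, along which it advances by
\[
\Theta(\sigma)=\int\frac{\sigma A\,|dr|}{f\sqrt{f^2-\sigma^2}} .
\]
Consider $\sigma<\min(f(r_0),f(r_1),f(a))$ with $\sigma\ne0,\frac12$. The arcs fall into
countably many types, according to the initial sign of $\dot r$, the winding in $r$, and
the number of turning points.

For a type without turning points, $\Theta$ is strictly increasing. For a type with turning
points we have $\sigma>\frac12$, and these points lie in $a<|r|<\pi$. There $A$ is analytic
and $f'\ne0$, so $\Theta$ is analytic. It tends to infinity as $\sigma\downarrow\frac12$,
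because $(f-\frac12)^{-1/2}$ is not integrable at $r=\pi$. In both cases the level sets of
$\Theta$ are countable.

Joining two given points, or closing up, forces $\Theta$ into a countable set, and hence
$\sigma$ into a countable set. This proves the second claim, on taking $r_0=r_1=0$. It also
proves \eqref{E:nonfocal} for $\kappa\in\mathcal F_0$.

Finally, the measure of the set of directions at $x$ that reach $y$ at a time in $[1/k,k]$
is upper semicontinuous in $(\kappa,x,y)$. The condition that it be less than $1/k$ for all
$x,y$ is therefore open. The intersection of these conditions over $k$ is
\eqref{E:nonfocal}.
\end{proof}

\subsection{Anisotropic clusters}
Fix $\kappa\in\mathcal F_a$ with $a>0$ small. The Laplacian $\Delta_\theta$ of $S^{n-1}$
commutes with $\Delta$, and we choose the $\varphi_j$ with
$\Delta_\theta\varphi_j=\tau_j^2\varphi_j$. Let $\mu_\ell=\sqrt{\ell(\ell+n-1)}$ be the
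frequencies of $S^n$, and put $h=1/\mu_\ell$. Let $\eta=\eta_\ell\le\mu_\ell^{1/2}$ lie in
$\frac12+\mathbb Z$. Choose $\la^\pm$ with
\[
1/\ell\le\pm(\la^\pm-\mu_\ell)\le2/\ell
\]
so that none of $\la^\pm,\la^\pm+\eta$ is a frequency of $M$. The windows
$[\la^\pm,\la^\pm+\eta]$ differ by the intervals $I=[\la^-,\la^+]$ and $I'=I+\eta$. Along a
subsequence, the functionals
\[
b\longmapsto h^{n-1}\sum_{\la_j\in I}\ip{\mathrm{Op}_h(b)\varphi_j}{\varphi_j}
\]
converge to a finite positive measure $\nu$ on $S^*M$. Define $\nu'$ in the same way from
$I'$.

\begin{lemma}\label{L:cluster}
The measure $\nu$ is supported in $\{\sigma\ge f(a)\}$, its mass is at least a constant
$c_a>0$, and $\nu'=0$.
\end{lemma}

\begin{proof}
We first use the argument of Duistermaat and Guillemin \cite{DG}. Fix
$0\le\rho_1\in\mathcal S_1$ with $\rho_1>1$ near $0$. For fixed $T$ and large $\ell$, the
indicator of $I$ is at most $\rho_1(T(\cdot-\mu_\ell))$. Suppose no covector in the support
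of $b$ has a period in $(0,T]$. Then only $t=0$ contributes to the microlocalized wave
trace, and
\[
h^{n-1}\tr\big(\mathrm{Op}_h(b)\,\rho_1(T(\sqrt\Delta-\mu_\ell))\,\mathrm{Op}_h(b)^*\big)
\longrightarrow\frac{C}{T}\int_{S^*M}|b|^2 .
\]
Taking $T$ small shows that $\nu$ is absolutely continuous. Letting $T\to\infty$ shows that
it is carried by the periodic covectors. The same holds for $\nu'$. By Lemma \ref{L:geo},
both measures are carried by $\{\sigma>f(a)\}$.

Fix a small $\delta>0$. Consider a joint eigenfunction, on $M$ or on $S^n$, whose angular
frequency is at least $f(a)+\delta$ times its total frequency. The region
$f\le f(a)+\delta/2$ is classically forbidden, so the eigenfunction is $O(h^\infty)$ there.
After a cutoff in $r$ it is supported in the belt, and it is an $O(h^\infty)$ quasimode on
the other manifold.

The $\mu_\ell$-eigenspace of $S^n$ contains each angular harmonic of degree at most $\ell$
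once. At least $c_a\mu_\ell^{n-1}$ independent ones satisfy the condition above. Each
produces an eigenfunction of $M$ with the same angular factor and with frequency in $I$.
This bounds the mass of $\nu$ from below.

On the other hand, $I'$ is at distance $\frac12-o(1)$ from all frequencies of $S^n$. So
$\tau_j<(f(a)+\delta)\la_j$ whenever $\la_j\in I'$ and $\ell$ is large. The symbol of
$h^2\Delta_\theta$ is $\sigma^2$, so $\nu'\{\sigma>f(a)+\delta\}=0$. Letting $\delta\to0$
gives $\nu'=0$.
\end{proof}

\subsection{The jump of the second chaos}

\begin{proposition}\label{P:jump}
There are $a_0,\eta_1>0$, depending only on $n$ and $\iota$, with the following property.
Let $\kappa\in\mathcal F_a$ with $0<a<a_0$. Then there is $c>0$ such that, for all large
$\ell$ and all $\eta\in(\frac12+\mathbb Z)\cap[\eta_1,\mu_\ell^{1/2}]$,
\[
\max_\pm\Var X_{\la^\pm}(1)[2]\ge c\,\eta^{-3}\mu_\ell^{1-n}.
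\]
\end{proposition}

\begin{proof}
It suffices to prove the bound along a subsequence of any given sequence
$(\ell,\eta_\ell)$, with $c$ independent of the sequence. So we may assume that $\nu$ and
$\nu'$ exist.

We first choose a test variable. The function $k(\w,\w')=6\ip{\cc_4}{S_\w\otimes S_{\w'}}$
is a rotation-invariant polynomial, even in each variable. It is nonzero, since
$k(\w,\w)=6\hat\cc_4$. Its average over the equator $\{\w_r=0\}$ has the form
$P(|\w'_\theta|^2)$ for a polynomial $P$. This average does not vanish identically, because
the Funk transform is injective on even functions. By symmetry, for every $\w$ with
$\w_r=0$,
\begin{equation}\label{E:Funk}
\int k(\w,\w')\,P(|\w'_\theta|^2)\,d\w'=\int P(|\w'_\theta|^2)^2\,d\w'=:\gamma_0>0 .
\end{equation}
Summing over the common part $[\la^+,\la^-+\eta]$ of the two windows, put
\[
W=\sum_jP(h^2\tau_j^2)(a_j^2-1),\qquad
\Sigma_W(x)=N_0^{-1}\sum_jP(h^2\tau_j^2)\,J\varphi_j(x)^{\otimes2},
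\]
with $N_0$ taken at $\la=\mu_\ell$. Then $\Var W\le CN_0$.

Normalize both fields by this $N_0$, and use $h=1/\mu_\ell$ for both. This changes the
statistics only by factors $1+o(1)$. Call the resulting statistics $X^\pm$ and the jet
covariances $\Sigma^\pm$. By \eqref{E:chaos},
\begin{equation}\label{E:covW}
\Cov(X^\pm,W)=2\int_M\ip{\cc_2(\Sigma^\pm(x))}{\Sigma_W(x)}\,dx .
\end{equation}
Since $P(h^2\Delta_\theta)$ is a differential operator, \eqref{E:Weyl} gives
\begin{equation}\label{E:approx}
\Sigma^\pm=\Sigma_\infty+O(\eta^{-1})+o(1),\qquad
\Sigma_W=\int P(f^2|\w'_\theta|^2)\,S_{\w'}\,d\w'+O(\eta^{-1})+o(1).
\end{equation}
The constants in $O(\eta^{-1})$ depend only on $n$ and $\iota$. Also, for a constant
$c_n>0$,
\[
\Sigma^--\Sigma^+=\frac{c_n}\eta\,(S_I-S_{I'}),\qquad
S_I(x):=h^{n-1}\sum_{\la_j\in I}J\varphi_j(x)^{\otimes2}\ge0 .
\]
The measures $S_I\,dx$ converge weakly to the projection of $S_\w\,d\nu$ to $M$. By Lemma
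\ref{L:cluster}, $S_{I'}\to0$ in $L^1$.

Subtract the two identities \eqref{E:covW}, and write the difference of the values of
$\cc_2$ as the integral of $d\cc_2$ along the segment from $\Sigma^+$ to $\Sigma^-$. By
\eqref{E:heat} and \eqref{E:approx},
\[
\frac\eta{2c_n}\Cov(X^--X^+,W)
=\int_{S^*M}\Big(\int k(\w,\w')P(f^2|\w'_\theta|^2)\,d\w'+O(\eta^{-1})\Big)d\nu+o(1).
\]
On the support of $\nu$ we have $1-f\le Ca^2$ and $|\w_r|\le Ca$. By \eqref{E:Funk}, the
integrand is at least $\gamma_0-Ca-C/\eta_1$. This exceeds $\gamma_0/2$ for suitable $a_0$
and $\eta_1$. Since $\nu$ has mass at least $c_a$, one of $|\Cov(X^\pm,W)|$ is at least
$c/\eta$. As $W$ lies in the second chaos, for that sign
\[
\Var X^\pm[2]\ge\frac{\Cov(X^\pm,W)^2}{\Var W}\ge\frac c{\eta^2N_0}.\qedhere
\]
\end{proof}

Since $\mu_{\ell+1}-\mu_\ell\to1$, Theorem \ref{T:wide}(iii) follows at once.

\begin{proof}[Proof of Theorem \ref{T:main}(iii)]
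Fix $\eta\in\frac12+\mathbb Z$ with $\eta\ge\eta_1$. Let $\mathcal U_k$ be the set of
$\kappa\in\mathcal F$ for which some $\la>k$ has the following properties: neither $\la$ nor
$\la+\eta$ is a frequency, $\Sigma(x)>0$ for all $x$, and
\[
\Var X_\la(1)[2]>k\,\delta(\la/\eta)\,\la^{1-n}.
\]
For such a $\la$, the kernel $\Pi$ depends continuously on $\kappa$ in the $C^\infty$
topology. So $\mathcal U_k$ is open, by \eqref{E:var}. By Proposition \ref{P:jump} it
contains $\mathcal F_a$ for $0<a<a_0$, so it is dense.

By Baire's theorem and Lemma \ref{L:geo}, some $\kappa$ satisfies \eqref{E:nonfocal} and
lies in every $\mathcal U_k$, for both statistics. The metric $\eta^2g_\kappa$ also
satisfies \eqref{E:nonfocal}. Its unit window at frequency $\la/\eta$ is the window
$[\la,\la+\eta]$ of $g_\kappa$, and the rescaling multiplies $X_\la(1)$ by $\eta^n$. This
metric has the required properties.
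\end{proof}

\begin{thebibliography}{DNPR}

\bibitem[AL]{AL} M. Ancona and T. Letendre, \emph{Multijet bundles and application to the
finiteness of moments for zeros of Gaussian fields}, arXiv:2307.10659.

\bibitem[AW]{AW} J.-M. Aza\"is and M. Wschebor, \emph{Level sets and extrema of random
processes and fields}, Wiley, 2009.

\bibitem[B\'er]{Ber} P. B\'erard, \emph{On the wave equation on a compact Riemannian manifold
without conjugate points}, Math. Z. 155 (1977).

\bibitem[Be]{Be} M. V. Berry, \emph{Statistics of nodal lines and points in chaotic quantum
billiards: perimeter corrections, fluctuations, curvature}, J. Phys. A 35 (2002).

\bibitem[CW]{CW} V. Cammarota and I. Wigman, \emph{Fluctuations of the total number of
critical points of random spherical harmonics}, Stochastic Process. Appl. 127 (2017).

\bibitem[CH]{CH} Y. Canzani and B. Hanin, \emph{Local universality for zeros and critical
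points of monochromatic random waves}, Comm. Math. Phys. 378 (2020); arXiv:1610.09438.

\bibitem[DNPR]{DNPR} G. Dierickx, I. Nourdin, G. Peccati and M. Rossi, \emph{Small scale CLTs
for the nodal length of monochromatic waves}, arXiv:2005.06577.

\bibitem[DG]{DG} J. J. Duistermaat and V. Guillemin, \emph{The spectrum of positive elliptic
operators and periodic bicharacteristics}, Invent. Math. 29 (1975).

\bibitem[Ga]{Ga} L. Gass, \emph{Spectral criteria for the asymptotics of local functionals of
Gaussian fields and their application to nodal volumes and critical points},
arXiv:2501.07356.

\bibitem[GS]{GS} L. Gass and M. Stecconi, \emph{The number of critical points of a Gaussian
field: finiteness of moments}, arXiv:2305.17586.

\bibitem[Ke]{Ke} B. Keeler, \emph{A logarithmic improvement in the two-point Weyl law for
manifolds without conjugate points}, Ann. Inst. Fourier; arXiv:1905.05136.

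\bibitem[Ko]{Ko} H. K\"osters, \emph{On the second-order correlation function of the
characteristic polynomial of a real symmetric Wigner matrix}, Electron. Commun. Probab. 13
(2008); arXiv:0803.0932.

\bibitem[KL]{KL} M. Kratz and J. Le\'on, \emph{Central limit theorems for level functionals of
stationary Gaussian processes and fields}, J. Theoret. Probab. 14 (2001).

\bibitem[MRW]{MRW} D. Marinucci, M. Rossi and I. Wigman, \emph{The asymptotic equivalence of
the sample trispectrum and the nodal length for random spherical harmonics}, Ann. Inst. Henri
Poincar\'e Probab. Stat. 56 (2020).

\bibitem[NP]{NP} I. Nourdin and G. Peccati, \emph{Normal approximations with Malliavin
calculus}, Cambridge University Press, 2012.

\bibitem[NPR]{NPR} I. Nourdin, G. Peccati and M. Rossi, \emph{Nodal statistics of planar
random waves}, Comm. Math. Phys. 369 (2019).

\bibitem[SV]{SV} Yu. Safarov and D. Vassiliev, \emph{The asymptotic distribution of
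eigenvalues of partial differential operators}, Amer. Math. Soc., 1997.

\bibitem[So1]{So1} C. D. Sogge, \emph{Concerning the $L^p$ norm of spectral clusters for
second-order elliptic operators on compact manifolds}, J. Funct. Anal. 77 (1988).

\bibitem[So2]{So2} C. D. Sogge, \emph{Hangzhou lectures on eigenfunctions of the Laplacian},
Princeton University Press, 2014.

\bibitem[ST1]{ST1} M. Stecconi and A. P. Todino, \emph{New chaos decomposition of Gaussian
nodal volumes}, arXiv:2505.22350.

\bibitem[ST2]{ST2} M. Stecconi and A. P. Todino, \emph{Statistics on Yau's conjecture:
Variance asymptotics}, arXiv:2607.09946.

\bibitem[Wi]{Wi} I. Wigman, \emph{Fluctuations of the nodal length of random spherical
harmonics}, Comm. Math. Phys. 298 (2010).

\bibitem[Yo]{Yo} Y. Yomdin, \emph{The set of zeroes of an ``almost polynomial'' function},
Proc. Amer. Math. Soc. 90 (1984).

\end{thebibliography}

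\end{document}
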